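\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[text={6.6in,8.6in}]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem*{main}{Main Theorem}
\newtheorem*{mainarea}{Main Theorem for the large area limit}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\db}{\overline{\partial}}
\newcommand{\ov}{\overline}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cx}{\mathbb C}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The curvature operator of the Ginzburg--Landau vortex moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

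\begin{abstract}
We prove that the $L^2$-metric on the moduli space of critically coupled Ginzburg--Landau vortices on the plane, a flat torus or a round sphere has nonnegative curvature operator, for any number of vortices of any size. Modulo translations, all sectional curvatures are positive. The proof rests on an exact formula for the Riemann tensor in terms of the Berry curvature. On an arbitrary closed surface, the same formula bounds the curvature operator from below in the large area limit, uniformly through vortex collisions.
\end{abstract}

\maketitle

\section*{Introduction}

At critical coupling, the minimizers of the 2-dimensional Ginzburg--Landau energy are the $\tau$-vortices. They exert no static forces on one another, and the moduli space $\M_\tau$ of $d$ vortices on a surface $\Sigma$ is the symmetric product $\Sym^d(\Sigma)$ \cite{T80,B90}. The kinetic energy defines a K\"ahler metric $g_\tau$ on $\M_\tau$, the $L^2$-metric. Slowly moving vortices follow its geodesics \cite{S94}, and its Laplacians govern their low energy quantum mechanics. The metric is almost never known in closed form, so one would like at least to know the sign of its curvature.

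As the vortices move, their fields are transported by the Berry connection. Nagy \cite{N17} computed the curvature of this connection, and found its holonomy in the large area limit along loops that avoid collisions. By O'Neill's formula, the Berry curvature contributes positively to the curvature of $g_\tau$. There is a competing contribution of the same size, from the second fundamental form of the space of solutions. Both are nonlocal, and the problem is to compare them.

\medskip

Samols \cite{S92} found numerically that the moduli space of two centered vortices in the plane is a rounded cone of positive curvature. The asymptotic metric of Manton and Speight \cite{MS03} for well separated vortices has nonnegative Ricci curvature; see the introduction of \cite{BR14}. Biswas and Schumacher \cite{BS09} expressed the curvature tensor through Green's operators, and asserted that the holomorphic bisectional curvature is always nonnegative. B\"okstedt and Rom\~ao \cite{BR14} and Biswas \cite{B13} showed that this fails in genus at least two, for every K\"ahler metric on $\Sym^d(\Sigma)$. To our knowledge, the sign of the sectional curvature of $g_\tau$ has not been determined rigorously even for two vortices in the plane.

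We show that on the remaining model surfaces a much stronger positivity holds. Recall that the curvature operator $\Rm$ is the Riemann tensor viewed as a quadratic form on all bivectors. Its nonnegativity implies that of the sectional curvature, which in turn implies that of the bisectional and Ricci curvatures. On a K\"ahler manifold, $\Rm$ depends only on the $(1,1)$-part of a bivector. Let $\tau_0=4\pi d/\mathrm{Area}(\Sigma)$ be the Bradlow limit, with $\tau_0=0$ for the plane.

\begin{main}
{\rm [The curvature of the $\tau$-vortex moduli space]} Let $\Sigma$ be the Euclidean plane, a flat torus or a round sphere. For all $d\geqslant1$ and $\tau>\tau_0$ the following hold.
\begin{enumerate}
\item {\rm [Sign]} The curvature operator of $(\M_\tau,g_\tau)$ is nonnegative.
\item {\rm [Strictness]} Let $\cN\subset T\M_\tau$ be spanned by the translations of $\Sigma$, with $\cN=0$ for the sphere. Then $\Rm$ is positive definite on the real $(1,1)$-bivectors of $\cN^\perp$. In particular, every 2-plane in $\cN^\perp$ has positive sectional curvature.
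\item {\rm [Centered vortices]} For $d\geqslant2$, the moduli space of $d$ centered vortices in the plane is complete, has positive sectional curvature, and carries no nonzero $L^2$ harmonic form of any degree.
\end{enumerate}
The surface need not be homogeneous if its curvature is balanced by a magnetic field:
\begin{enumerate}
\item[(4)] {\rm [Curved spheres]} Statements (1) and (2) hold on every sphere of Gauss curvature $K\geqslant0$, for vortices in the external field $k=K$; see \eqref{eq:vortex}.
\end{enumerate}
\end{main}

By \cite{BR14,B13}, the list of surfaces in Statement~(1) contains every closed oriented surface of constant curvature for which it could hold. Statement~(1) makes Rauch and Toponogov comparison available for slow vortex motion, through arbitrary collisions. Statement~(3) says that the supersymmetric quantum mechanics of centered vortices has no normalizable ground state. This is the planar vortex counterpart of the question that Sen's conjecture addresses for monopoles; cf.\ \cite{BR14}.

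On a general closed surface, without an external field, we obtain a lower bound. Let $\dist_\infty$ be the distance that $\Sym^d(\Sigma)$ inherits from the Riemannian product $\Sigma^d$.

\begin{mainarea}
Let $\Sigma$ be any closed oriented Riemannian surface, let $d\geqslant1$, and put $\widehat g_\tau=g_\tau/(\pi\tau)$.
\begin{enumerate}
\item {\rm [Lower bound]} There is a constant $C$ such that for all large $\tau$ the curvature operator of $\widehat g_\tau$ is at least $-C$ on all of $\M_\tau$.
\item {\rm [Convergence]} As $\tau\to\infty$, the distance function of $\widehat g_\tau$ converges uniformly to $\dist_\infty$.
\end{enumerate}
\end{mainarea}

Thus the large area limit of \cite{N17} extends across the big diagonal as a noncollapsed limit with curvature bounded below.

\medskip

The proof has two steps. First, we lift tangent vectors of $\M_\tau$ to $\M_\tau\times\Sigma$ so that they move with the magnetic flux. The two competing terms then combine into three nonlocal terms and a local one (Theorem~\ref{thm:formula}). Such lifts, and the elliptic equation for the associated Schur complement, come from work of Siu and Schumacher on families of K\"ahler--Einstein manifolds \cite{S12}. The conversion of a second fundamental form into a resolvent follows Berndtsson \cite{Be11}.

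This formula does not yet give the sign of $\Rm$, because one of its terms is indefinite on bivectors. In the second step, the diamagnetic inequality shows that this term is dominated by one of the Berry terms, pointwise on $\Sigma\times\Sigma$. The idea of comparing two-point kernels is modeled on Wu's theorem on the Weil--Petersson curvature operator \cite{W14}, where both terms involve the same scalar Green's function.

\medskip

Section~\ref{sec:gl} fixes the notation. Section~\ref{sec:berry} treats the Berry connection and its reduced curvature, and Section~\ref{sec:tensor} contains the formula for the Riemann tensor. The Main Theorem is proved in Section~\ref{sec:operator}, and its large area version in Section~\ref{sec:area}.

\section{Ginzburg--Landau Theory on Surfaces}\label{sec:gl}

\subsection{The $\tau$-vortex equations}

Let $\Sigma$ be the Euclidean plane or a closed, connected, oriented Riemannian surface, with Gauss curvature $K$. Integrals are taken with respect to area, and $L^2$-products are linear in the first argument. Let $L\to\Sigma$ be a Hermitian line bundle of degree $d\geqslant1$. Fix a smooth function $k\geqslant0$, with $k=0$ when $\Sigma$ is the plane. The {\em $\tau$-vortex equations in the external field $k$} are
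\begin{equation}\label{eq:vortex}
i\Lambda F_\nabla+k=w,\qquad \db_\nabla\Phi=0,\qquad\text{where } w=\tfrac12\big(\tau-|\Phi|^2\big).
\end{equation}
On the plane we consider solutions of finite energy and flux $2\pi d$. The usual equations have $k=0$. A constant $k$ only replaces $\tau$ by $\tau-2k$, and a variable one is known as a magnetic impurity \cite{TW14}. We abbreviate
\[
\phi=\Phi/\sqrt2,\qquad \rho=|\phi|^2,\qquad \mu=\tau/2,\qquad\text{so that}\qquad w+\rho=\mu .
\]

Let $T=T^{1,0}\Sigma$, and use the metric to identify $(1,0)$-forms with sections of $T^{-1}=\ov T$ and $(0,1)$-forms with sections of $T$. For a Hermitian line bundle $E$ with a unitary connection, the two halves of the covariant derivative become operators
\[
\partial:\Gamma(E)\to\Gamma(E\otimes T^{-1}),\qquad \db:\Gamma(E)\to\Gamma(E\otimes T).
\]
They are $\nabla_e$ and $\nabla_{\bar e}$, where $e=(e_1-ie_2)/\sqrt2$ for an oriented orthonormal frame $e_1,e_2$. They obey the Leibniz rule, and
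\begin{equation}\label{eq:rules}
\ov{\partial s}=\db\bar s,\qquad \partial^*=-\db,\qquad \partial\db-\db\partial=F_E,\qquad \partial\db+\db\partial=-\nabla^*\nabla .
\end{equation}
Here $F_E$ is $i\Lambda$ of the curvature of $E$, so $F_L=w-k$ and $F_T=K$. Putting $P=\partial\phi$, we get
\begin{equation}\label{eq:P}
\db P=-(w-k)\phi,\qquad \partial w=-\bar\phi P .
\end{equation}
On functions, the operator
\[
H=-\partial\db+\rho=\tfrac12\Delta+\tfrac12|\Phi|^2
\]
is positive and has a bounded inverse $G$. Its Green's function $G(x,y)$ is symmetric and positive.

\begin{lem}\label{lem:w}
We have $Hw=|P|^2+k\rho$ and $0<w\leqslant\mu$. Suppose that $k=0$, and that $\tau$ is large if $\Sigma$ is closed. Then $|P|\leqslant C\mu$, with $C$ independent of $\tau$ and of the vortex.
\end{lem}

\begin{proof}
The equation follows from \eqref{eq:P}. Its right-hand side is nonnegative and not identically zero, so $w>0$. Hence $|\phi|\leqslant\sqrt\mu$, and $|F_L|\leqslant\mu$ when $k=0$. On a disk of radius $r=\mu^{-1/2}$ the bundle $L$ then has a holomorphic frame of norm $e^{\chi}$ with $|\chi|+r|d\chi|\leqslant C$. The Cauchy estimate gives $|P|\leqslant C\sqrt\mu/r$.
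\end{proof}

\subsection{The $\tau$-vortex moduli space}

In the presence of $k$, the Bradlow limit is
\[
\tau_0=\frac{4\pi d+2\int k}{\mathrm{Area}(\Sigma)}.
\]
For $\tau>\tau_0$, the zero divisor of $\Phi$ identifies the moduli space $\M_\tau$ with $\Sym^d(\Sigma)$. This is due to Taubes \cite{T80} on the plane and to Bradlow \cite{B90} on closed surfaces. Bradlow's reduction to the equation of Kazdan and Warner \cite{KW74} is unchanged by $k$.

Extend $L$ to $\M_\tau\times\Sigma$ as the line bundle of the universal divisor, and let $\Phi$ be its tautological section. On each slice $\{D\}\times\Sigma$ there is a unique Hermitian metric on $L$ for which $\Phi$ and the Chern connection solve \eqref{eq:vortex}. The linearization of this scalar equation is $H$, so the metric depends smoothly on $D$. From now on $\nabla$ is the Chern connection on $\M_\tau\times\Sigma$. Its curvature $F$ is closed and of type $(1,1)$.

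Put $u=\log(\rho/\mu)<0$. On the plane, $u$ and its derivatives in $x\in\Sigma$ decay exponentially \cite{JT80}. So do its derivatives in $D$, locally uniformly in $D$. Indeed, outside a disk they are square integrable, by the implicit function theorem, and $H$ maps each of them to a sum of products of lower ones.

\subsection{The horizontal distribution}

Define $\cL:\Gamma(T\oplus L)\to\Gamma(\cx\oplus(L\otimes T))$ by
\[
\cL(\alpha,\psi)=\big(\partial\alpha+\bar\phi\psi,\ \db\psi+\alpha\phi\big),\qquad
\cL^*(f,\xi)=\big(-\db f+\bar\phi\xi,\ f\phi-\partial\xi\big).
\]
The pair $(\alpha,\psi)$ stands for the variation $a$ of the connection with $a^{0,1}=\alpha$, together with the variation $\sqrt2\psi$ of $\Phi$. The $L^2$-kernel of $\cL$ consists of the solutions of the linearized equations that are orthogonal to the gauge orbit. This is the horizontal space of \cite[Section~1.3]{N17}. Since $\db\phi=0$, we have $\cL\cL^*=H\oplus H'$, where
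\begin{equation}\label{eq:Hprime}
H'=-\db\partial+\rho=-\partial\db+\mu+K-k\qquad\text{on }L\otimes T .
\end{equation}
This operator is also positive, with bounded inverse.

The letters $X,Y,Z,W$ denote holomorphic coordinate vector fields on $\M_\tau$. Put
\[
\alpha_X=F(X,\bar e),\qquad \psi_X=\nabla_X\phi,\qquad V_X=(\alpha_X,\psi_X).
\]

If $\db\psi+\alpha\phi=0$, then $\psi-f\phi$ is locally holomorphic whenever $\db f=-\alpha$. Its restriction to $D$ is a well defined element of $H^0(L|_D)=T^{1,0}_D\Sym^d(\Sigma)$, which we call the {\em class} of $(\alpha,\psi)$.

\begin{lem}\label{lem:horizontal}
The map $X\mapsto V_X$ is an isomorphism onto $\ker\cL$. If $\Sigma$ is closed, then $V_X$ has the least $L^2$-norm among the solutions of $\db\psi+\alpha\phi=0$ of class $X$.
\end{lem}

\begin{proof}
Applying $\nabla_X$ to $\db\phi=0$ gives $\db\psi_X+\alpha_X\phi=0$. Since $F$ is closed,
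\begin{equation}\label{eq:Xw}
\partial\alpha_X=Xw=-\bar\phi\psi_X .
\end{equation}
So $\cL V_X=0$. In a holomorphic trivialization, $\psi_X$ is $X(\phi)$ plus a smooth multiple of $\phi$, hence $V_X$ has class $X$. A solution of class zero has the form $\cL^*(f,0)$, and so is orthogonal to $\ker\cL$. Both claims follow.
\end{proof}

The $L^2$-metric is therefore $g_{X\bar Y}=\ip{V_X}{V_Y}$. The real vector $X+\bar X$ has squared length $2g_{X\bar X}$.

\section{The Berry Connection}\label{sec:berry}

By Lemma~\ref{lem:horizontal}, parallel transport by $\nabla$ in the directions of $\M_\tau$ is horizontal. It is thus the Berry connection, and the {\em Berry curvature} is the function $\Omega_{X\bar Y}=F(X,\bar Y)$ on $\Sigma$. Holomorphicity of $\phi$ and closedness of $F$ give
\begin{equation}\label{eq:barY}
\nabla_{\bar Y}V_X=\big(\db\Omega_{X\bar Y},\,-\Omega_{X\bar Y}\phi\big)=-\cL^*(\Omega_{X\bar Y},0).
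\end{equation}
Differentiating $\partial\alpha_X+\bar\phi\psi_X=0$ along $\bar Y$, we recover the formula of \cite[Theorem~3.2]{N17}:
\begin{equation}\label{eq:berry}
\Omega_{X\bar Y}=G\big(\psi_X\bar\psi_Y\big).
\end{equation}

The next lemma displays the two competing contributions to the curvature. It is a special case of the formula in \cite{BS09}, and we include the short proof to fix signs. Our convention is that $R_{X\bar YZ\bar W}=-Z\bar Wg_{X\bar Y}$ at the center of normal coordinates.

\begin{lem}\label{lem:gauss}
The metric $g$ is K\"ahler. With $S_{XZ}=\alpha_X\psi_Z+\alpha_Z\psi_X$, its curvature is
\[
R_{X\bar YZ\bar W}=\int\big(\psi_X\bar\psi_Y\,\Omega_{Z\bar W}+\psi_X\bar\psi_W\,\Omega_{Z\bar Y}\big)-\ip{H'^{-1}S_{XZ}}{S_{YW}} .
\]
\end{lem}

\begin{proof}
By \eqref{eq:barY}, $\bar Wg_{X\bar Y}=\ip{V_X}{\nabla_WV_Y}$. This is symmetric in $Y$ and $W$, because $F$ is closed and of type $(1,1)$. So $g$ is K\"ahler, and
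\[
Z\bar Wg_{X\bar Y}=\ip{\nabla_ZV_X}{\nabla_WV_Y}+\ip{V_X}{\nabla_{\bar Z}\nabla_WV_Y}.
\]
Commuting derivatives and using \eqref{eq:barY} again gives
\[
\nabla_{\bar Z}\nabla_WV_Y=-\cL^*(W\Omega_{Y\bar Z},0)-\big(0,\ \Omega_{Y\bar Z}\psi_W+\Omega_{W\bar Z}\psi_Y\big),
\]
which accounts for the integral. Differentiating $\cL V_X=0$ gives $\cL(\nabla_ZV_X)=(0,-S_{XZ})$. At the center of normal coordinates $\nabla_ZV_X$ is orthogonal to $\ker\cL$, so it equals $-\cL^*(0,H'^{-1}S_{XZ})$. This accounts for the last term.
\end{proof}

By \eqref{eq:Xw}, the field $w$ is transported with velocity $-\alpha_X/w$ as the divisor moves. This suggests the variables
\[
v_X=\frac{\alpha_X}{w}\in\Gamma(T),\qquad p_X=\psi_X-v_XP\in\Gamma(L),\qquad b_X=\db v_X\in\Gamma(T^2).
\]
On a flat surface without external field, $p_X$ and $b_X$ vanish when $X$ is a translation. Put $\gamma=k\rho+Kw$ and
\[
m_{X\bar Y}=w\,v_X\bar v_Y,\qquad
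n_{X\bar Y}=\frac\mu w\,p_X\bar p_Y+w\,b_X\bar b_Y+\gamma\,v_X\bar v_Y .
\]
We call $c_{X\bar Y}=\Omega_{X\bar Y}-m_{X\bar Y}$ the {\em reduced Berry curvature}. When only one vector $X$ is involved, we drop the subscripts.

On the plane, division by $w$ causes no difficulty at infinity. Outside a disk, $\eta=Xu$ solves $H\eta=0$, while $Hw\geqslant0$, so $|\eta|\leqslant Cw$ by the maximum principle. There $-u$ is comparable to $w$ and solves a linear equation with bounded coefficients, so it obeys Harnack's inequality. By interior estimates, all $x$-derivatives of $u$ and $\eta$ are $O(w)$. Since $\psi=\eta\phi$, $\alpha=-\db\eta$ and $P=(\partial u)\phi$, the field $v$ is bounded and $p$, $m$, $n$ are $O(w)$, together with all their derivatives. This justifies every integration by parts below.

\begin{lem}\label{lem:reduced}
We have
\begin{equation}\label{eq:first}
w\,\partial v=-\bar\phi p,\qquad \db p=-bP-kv\phi,\qquad \partial(wb)=-\frac\mu w\bar Pp+\gamma v,
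\end{equation}
and
\begin{equation}\label{eq:Hm}
Hm=|\psi|^2-n .
\end{equation}
Consequently $c_{X\bar Y}=Gn_{X\bar Y}$, and
\begin{equation}\label{eq:norm}
g_{X\bar X}=\int n+\mu\int m .
\end{equation}
\end{lem}

\begin{proof}
The first two identities in \eqref{eq:first} follow at once from \eqref{eq:P} and $\cL V_X=0$. For the third, write $wb=\db\alpha+v\phi\bar P$, and add
\begin{align*}
\partial\db\alpha&=\db\partial\alpha+K\alpha=-\bar P\psi+(\rho+K)wv,\\
\partial(v\phi\bar P)&=-\frac\rho w\bar Pp+v|P|^2-(w-k)\rho v .
\end{align*}
Next, $\db m=\db(v\bar\alpha)=wb\bar v-v\phi\bar\psi$. Hence
\[
\partial\db m=\Big(-\frac\mu w\bar Pp+\gamma v\Big)\bar v+w|b|^2+\frac\rho w\,p\bar\psi-vP\bar\psi+\rho m .
\]
Substituting $\ov{vP}=\bar\psi-\bar p$ in the first term turns the right-hand side into $n-|\psi|^2+\rho m$. This is \eqref{eq:Hm}. Polarization and \eqref{eq:berry} give $c=Gn$. Finally, integrate \eqref{eq:Hm} and add $\int wm=\int|\alpha|^2$ to get \eqref{eq:norm}.
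\end{proof}

\section{The Curvature Tensor}\label{sec:tensor}

Define
\[
H_0=-\partial\db+\mu\quad\text{on }L\otimes T,\qquad B=\big(-\db\partial+\mu\big)^{-1}\quad\text{on }L\otimes T^2,
\]
and
\[
\sigma_{XZ}=b_Xp_Z+b_Zp_X-k\,v_Xv_Z\,\phi\in\Gamma(L\otimes T^2).
\]

\begin{thm}\label{thm:formula}
{\rm [The Riemann tensor]} For every $\Sigma$, $k$, $d$ and $\tau>\tau_0$,
\begin{equation}\label{eq:formula}
\begin{split}
R_{X\bar YZ\bar W}={}&\int\big(n_{X\bar Y}\,Gn_{Z\bar W}+n_{X\bar W}\,Gn_{Z\bar Y}\big)+\mu\ip{B\sigma_{XZ}}{\sigma_{YW}}\\
&+\int\gamma w\,v_Xv_Z\bar v_Y\bar v_W+\big\langle(H_0^{-1}-H'^{-1})S_{XZ},S_{YW}\big\rangle .
\end{split}
\end{equation}
The last term vanishes if $k=K$.
\end{thm}

\begin{proof}
The final claim follows from \eqref{eq:Hprime}. Both sides of \eqref{eq:formula} are symmetric in $X,Z$ and in $Y,W$, so we may take all four vectors to be equal. Then $S=2\alpha\psi$ and $\sigma=2bp-kv^2\phi$. By Lemma~\ref{lem:gauss}, we must show that
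\begin{equation}\label{eq:goal}
2\big\langle G|\psi|^2,|\psi|^2\big\rangle-\ip{H_0^{-1}S}{S}=2\ip{Gn}{n}+\mu\ip{B\sigma}{\sigma}+\int\gamma w|v|^4 .
\end{equation}

By \eqref{eq:Hm}, the Berry term is
\begin{equation}\label{eq:A}
\big\langle G|\psi|^2,|\psi|^2\big\rangle=\ip{Gn}{n}+\int m\big(|\psi|^2+n\big).
\end{equation}

For the other term we construct an approximate solution of $H_0\xi=S$. Put
\[
\xi=v(2p+vP),\qquad t=wv^2\phi .
\]
From \eqref{eq:P} and \eqref{eq:first} we get
\begin{equation}\label{eq:xit}
\db\xi=\sigma-t,\qquad \partial t=-\rho\xi+wv^2P .
\end{equation}
Since $S=w\xi+wv^2P$, this gives
\[
S=\mu\xi+\partial t=H_0\xi+\partial\sigma .
\]
The relation $H_0^{-1}\partial=\partial B$ implies $\ip{H_0^{-1}\partial\sigma}{\partial\sigma}=\|\sigma\|^2-\mu\ip{B\sigma}{\sigma}$. Therefore
\begin{equation}\label{eq:B}
\begin{split}
\ip{H_0^{-1}S}{S}&=\mu\|\xi\|^2+\|\db\xi\|^2-2\re\ip{\db\xi}{\sigma}+\|\sigma\|^2-\mu\ip{B\sigma}{\sigma}\\
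&=\mu\|\xi\|^2+\|t\|^2-\mu\ip{B\sigma}{\sigma}.
\end{split}
\end{equation}

In view of \eqref{eq:A} and \eqref{eq:B}, equation \eqref{eq:goal} follows by integrating the pointwise identity
\begin{equation}\label{eq:div}
2m\big(|\psi|^2+n\big)-\mu|\xi|^2-|t|^2=\gamma w|v|^4+\re\,\partial\big(wb\,\alpha\bar v^2+t\bar\psi\bar v\big).
\end{equation}
To prove it, put
\[
q_0=|v|^2|p|^2,\qquad q_1=|v|^2\re\big(p\,\ov{vP}\big),\qquad q_2=|v|^4|P|^2 .
\]
Then $m|\psi|^2=w(q_0+2q_1+q_2)$ and $|\xi|^2=4q_0+4q_1+q_2$, so the left-hand side of \eqref{eq:div} is
\begin{equation}\label{eq:lhs}
-2\rho q_0-4\rho q_1+(w-\rho)q_2+2w^2|b|^2|v|^2+2\gamma w|v|^4-|t|^2 .
\end{equation}
On the other hand, \eqref{eq:first}, \eqref{eq:xit} and $\cL V_X=0$ give
\begin{align*}
\re\,\partial\big(wb\,\alpha\bar v^2\big)&=-\mu q_1+\gamma w|v|^4+2w^2|b|^2|v|^2-\re\big(wb\bar v^2\bar\phi\psi\big),\\
\re\,\partial\big(t\bar\psi\bar v\big)&=-\rho(2q_0+3q_1+q_2)+w(q_1+q_2)-|t|^2+\re\big(w\bar bv^2\phi\bar\psi\big).
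\end{align*}
The last terms of these two lines cancel. What remains of their sum is \eqref{eq:lhs} minus $\gamma w|v|^4$, which proves \eqref{eq:div}.
\end{proof}

\section{The Curvature Operator}\label{sec:operator}

Every real $(1,1)$-bivector at a point of $\M_\tau$ can be written as
\[
\theta=\sum_{j=1}^d\theta_j\,x_j\wedge Jx_j,\qquad x_j=\frac{X_j+\bar X_j}{\sqrt2},
\]
where $X_1,\dots,X_d$ is a unitary basis and the $\theta_j$ are real. Writing $j$ for $X_j$ in subscripts, we have
\begin{equation}\label{eq:Rm}
|\theta|^2=\sum_j\theta_j^2,\qquad \Rm(\theta,\theta)=\sum_{i,j}\theta_i\theta_jR_{i\bar ij\bar j}.
\end{equation}
For a sesquilinear expression $f_{X\bar Y}$ we put $f_\theta=\sum_j\theta_jf_{j\bar j}$. The $\theta_j$ may have either sign, so the positivity of the operator $B$ says nothing about the sign of its contribution to \eqref{eq:Rm}.

Collect the variables of Section~\ref{sec:berry} into a section of $L\oplus T^2\oplus T$:
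\[
E_X=\Big(\sqrt{\mu/w}\;p_X,\ \sqrt w\;b_X,\ \sqrt{k\mu}\;v_X\Big).
\]
Let $n^0_{X\bar Y}$ be the pointwise Hermitian product of $E_X$ and $E_Y$. Since $\gamma=k\mu+(K-k)w$,
\begin{equation}\label{eq:n0}
n=n^0+(K-k)m .
\end{equation}
For $x,y\in\Sigma$ define the $3\times3$ matrix
\[
\Theta(x,y)=\sum_j\theta_j\,E_j(x)E_j(y)^*,
\]
and let $|\Theta|$ be its Hilbert--Schmidt norm. Let $B(x,y)$ be the integral kernel of $B$.

\begin{lem}\label{lem:twopoint}
For every $\theta$,
\[
\sum_{i,j}\theta_i\theta_j\Big(\big\langle Gn^0_{i\bar j},n^0_{i\bar j}\big\rangle+\mu\ip{B\sigma_{ij}}{\sigma_{ij}}\Big)\geqslant\iint\big(G(x,y)-|B(x,y)|\big)\,|\Theta(x,y)|^2 .
\]
\end{lem}

\begin{proof}
Work in unit frames at $x$ and $y$. Expanding the products gives
\[
\sum_{i,j}\theta_i\theta_j\,n^0_{i\bar j}(x)\,\ov{n^0_{i\bar j}(y)}=|\Theta(x,y)|^2 .
\]
Next, $\sqrt\mu\,\sigma_{ij}=E_i^{\mathsf T}QE_j$, where
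\[
Q=\begin{pmatrix}0&1&0\\1&0&0\\0&0&-\phi/\sqrt\mu\end{pmatrix}.
\]
This symmetric matrix has operator norm 1, since $\rho<\mu$. Hence
\[
\Big|\mu\sum_{i,j}\theta_i\theta_j\,\sigma_{ij}(x)\,\ov{\sigma_{ij}(y)}\Big|=\Big|\operatorname{tr}\big(\Theta^{\mathsf T}Q(x)\,\Theta\,\ov{Q(y)}\big)\Big|\leqslant|\Theta(x,y)|^2 .
\]
Integrate the first expression against the kernel of $G$, and the second against that of $B$.
\end{proof}

It remains to compare the two kernels. The bundle $L\otimes T^2$ has curvature $w-k+2K$, so \eqref{eq:rules} gives
\begin{equation}\label{eq:U}
B^{-1}=\tfrac12\nabla^*\nabla+\rho+U,\qquad U=\tfrac12(3w-k+2K).
\end{equation}
We use the diamagnetic inequality in the following form \cite{HSU77}. If $A\leqslant U$ is a bounded real function and the scalar operator $H+A$ has positive spectrum, then
\begin{equation}\label{eq:dia}
|B(x,y)|\leqslant G_A(x,y),
\end{equation}
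where $G_A$ is the Green's function of $H+A$.

\begin{thm}\label{thm:positive}
{\rm [The Berry curvature bound]} Suppose that $k=K\geqslant0$. Then $G(x,y)>G_U(x,y)$ for $x\neq y$, and
\begin{equation}\label{eq:positive}
\Rm(\theta,\theta)\geqslant\int\big(|\partial c_\theta|^2+\rho\,c_\theta^2\big)+\iint(G-G_U)\,|\Theta|^2 .
\end{equation}
\end{thm}

\begin{proof}
Here $U=\frac12(3w+K)>0$, so $G-G_U=GUG_U$ has a positive kernel. Also $n=n^0$ and $\gamma=K\mu$. By Theorem~\ref{thm:formula} and \eqref{eq:Rm},
\[
\Rm(\theta,\theta)=\ip{Gn_\theta}{n_\theta}+\int\frac{K\mu}{w}\,m_\theta^2+\sum_{i,j}\theta_i\theta_j\Big(\big\langle Gn_{i\bar j},n_{i\bar j}\big\rangle+\mu\ip{B\sigma_{ij}}{\sigma_{ij}}\Big).
\]
The first term is $\ip{c_\theta}{Hc_\theta}$ by Lemma~\ref{lem:reduced}, and the second is nonnegative. Apply Lemma~\ref{lem:twopoint} and \eqref{eq:dia}, with $A=U$, to the sum.
\end{proof}

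\begin{proof}[Proof of the Main Theorem]
On the plane and on a flat torus we have $k=K=0$. On a round sphere $K$ is constant, and the usual vortices with parameter $\tau$ are exactly the vortices in the field $k=K$ with parameter $\tau+2K$. So Theorem~\ref{thm:positive} applies in all the cases of the Main Theorem, including Statement~(4). It gives Statement~(1).

\smallskip

For Statement~(2), we first determine the vectors $X$ with $E_X\equiv0$. For these, $p=0$, $b=0$ and $Kv=0$. By \eqref{eq:first}, $v$ is parallel. On a sphere this forces $v=0$, so $V_X=0$ and $X=0$. On a flat surface $v$ is constant and $V_X=v\,(w,P)$, which is the horizontal lift of a translation. Conversely, translations have $E_X\equiv0$. Thus $E_X\equiv0$ exactly when $X\in\cN$.

Now suppose that $\Rm(\theta,\theta)=0$. By \eqref{eq:positive} and continuity, $\Theta\equiv0$. View $\theta$ as the Hermitian endomorphism of $T^{1,0}\M_\tau$ with $\theta X_j=\theta_jX_j$, and let $E_x$ be the linear map $X\mapsto E_X(x)$. Then $\Theta(x,y)=E_x\,\theta\,E_y^*$. The images of the maps $E_y^*$ span $\cN^\perp$, so the compression of $\theta$ to $\cN^\perp$ vanishes. If $\theta$ is a bivector of $\cN^\perp$, then $\theta=0$.

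Finally, a nonzero simple bivector $x\wedge y$ has nonzero $(1,1)$-part $\frac12(x\wedge y+Jx\wedge Jy)$, because $J$ preserves the orientation of any plane that it leaves invariant. This proves Statement~(2), and with it Statement~(4).

\smallskip

For Statement~(3), recall that the planar moduli space is the Riemannian product of the flat plane of translations and the centered moduli space \cite{S92}. The latter has positive sectional curvature by Statement~(2). To see that it is complete, put $I(D)=\int|x|^2w$. By \eqref{eq:Xw} and \eqref{eq:norm},
\[
|XI|=\Big|\int\alpha\,\partial|x|^2\Big|\leqslant\Big(2I\int m\Big)^{1/2}\leqslant\Big(\frac{2I}{\mu}\,g_{X\bar X}\Big)^{1/2}.
\]
So $\sqrt I$ is Lipschitz. It is also proper, since by Lemma~\ref{lem:w} we have $w\geqslant\mu/2$ on a disk of fixed radius around each zero of $\phi$. Completeness follows.

On a complete manifold with nonnegative curvature operator, the Bochner formula \cite{GM75} and a cutoff argument show that every $L^2$ harmonic form is parallel. A complete noncompact manifold with nonnegative Ricci curvature has infinite volume \cite{Y76}, so such a form is zero.
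\end{proof}

\section{The Large Area Limit}\label{sec:area}

Let $\Sigma$ be closed and $k=0$. Rescaling $\Phi$ identifies $g_\tau$ with the $L^2$-metric for the parameter 1 and the area form multiplied by $\tau$. Thus $\tau\to\infty$ is the large area limit. Throughout this section $\tau$ is large, $K_0=\max|K|$, and constants depend only on $\Sigma$ and $d$.

\begin{lem}\label{lem:estimates}
We have $H\geqslant\mu/C$. For unit vectors $X$ and $Y$,
\[
\|S_{XY}\|\leqslant C\mu^{1/2},\qquad \|m_{X\bar Y}\|+\|Gn^0_{X\bar Y}\|\leqslant C\mu^{-1/2}.
\]
\end{lem}

\begin{proof}
We use the inequality $\|f\|_{L^4}^2\leqslant C\|f\|\,(\|\nabla f\|+\|f\|)$. By Kato's inequality it also holds for sections. Since $\|w\|^2\leqslant\mu\int w=2\pi d\mu$, every real function $f$ satisfies
\[
\mu\|f\|^2=\int\rho f^2+\int wf^2\leqslant\int\rho f^2+C\sqrt\mu\,\|f\|\big(\|\nabla f\|+\|f\|\big).
\]
For large $\mu$ this gives $H\geqslant\mu/C$.

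By \eqref{eq:rules} and $\cL V_X=0$,
\[
\|\nabla\psi\|^2=2\|\alpha\phi\|^2+\int w|\psi|^2,\qquad \|\nabla\alpha\|^2=2\|\bar\phi\psi\|^2-\int K|\alpha|^2 .
\]
So $\|\nabla V_X\|^2\leqslant C\mu$ and $\|V_X\|_{L^4}^2\leqslant C\sqrt\mu$. This bounds $S_{XY}$. By \eqref{eq:berry} it also gives $\|\Omega_{X\bar X}\|\leqslant C\mu^{-1/2}$.

Lemma~\ref{lem:reduced} and \eqref{eq:n0} give
\[
m+Gn^0=\Omega-G(Km).
\]
Both terms on the left are nonnegative, and $\|G(Km)\|\leqslant\frac12\|m\|$ for large $\mu$. Hence each of them has norm at most $2\|\Omega\|$. The case $X\neq Y$ follows by polarization.
\end{proof}

\begin{lem}\label{lem:flux}
As $\tau\to\infty$, uniformly in $D=\sum z_j$, the function $u$ tends to zero in $L^2$ and the measure $w/2\pi$ tends weakly to $\delta_D=\sum\delta_{z_j}$.
\end{lem}

This is a known property of vortices (cf.\ \cite{HJS96}). We include a proof for the sake of the uniformity.

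\begin{proof}
The Poincar\'e--Lelong formula reads $\partial\db u=2\pi\delta_D-w$. The right-hand side has bounded total mass, so the functions $u$ with their means removed form a precompact set in $L^2$. Since $u<0$ and $\int(1-e^u)=2\pi d/\mu$, we have $u\to0$ in measure. The means are therefore bounded, and $u\to0$ in $L^2$. The second claim follows from the same formula.
\end{proof}

\begin{proof}[Proof of the Main Theorem for the large area limit]
For Statement~(1), let $|\theta|=1$. We must show that $\Rm(\theta,\theta)\geqslant-C/\mu$ for the metric $g_\tau$.

We have $H_0^{-1}-H'^{-1}=H_0^{-1}KH'^{-1}$, an operator of norm at most $C\mu^{-2}$. By Lemma~\ref{lem:estimates}, the last term of \eqref{eq:formula} is $O(\mu^{-1})$. The local term is $\int Km_{X\bar Y}m_{Z\bar W}=O(\mu^{-1})$. By \eqref{eq:n0} and the same lemma, replacing $n$ by $n^0$ in the first two terms also costs $O(\mu^{-1})$.

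In \eqref{eq:U} we now have $U\geqslant-K_0$, and $H\geqslant2K_0$ for large $\mu$. Put $G'=(H-K_0)^{-1}$. Lemma~\ref{lem:twopoint} and \eqref{eq:dia} give
\[
\Rm(\theta,\theta)\geqslant-\iint(G'-G)\,|\Theta|^2-\frac C\mu .
\]
The operator $G'-G=K_0GG'$ has a nonnegative kernel. Moreover $|\Theta(x,y)|^2\leqslant\nu(x)\nu(y)$, where $\nu=\sum_jn^0_{j\bar j}$. So the double integral is at most
\[
K_0\ip{G\nu}{G'\nu}\leqslant2K_0\|G\nu\|^2\leqslant C/\mu,
\]
by the spectral theorem and Lemma~\ref{lem:estimates}. This proves Statement~(1).

\smallskip

For Statement~(2), let $\dist_\tau$ be the distance function of $\widehat g_\tau$. We begin with the lower bound. Along a path with velocity $X+\bar X$, equation \eqref{eq:Xw} is a continuity equation for the measure $w/2\pi$, with velocity field $-(ve+\bar v\bar e)$. The speed of this measure in the quadratic Wasserstein distance $W_2$ is therefore at most $(\frac1\pi\int m)^{1/2}$ \cite{V03}. Since $n\geqslant-K_0m$, equation \eqref{eq:norm} gives
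\[
\frac1\pi\int m\leqslant\frac{2g_{X\bar X}}{\pi(\tau-2K_0)} .
\]
Hence
\[
W_2\Big(\frac{w_D}{2\pi},\frac{w_{D'}}{2\pi}\Big)\leqslant\Big(1-\frac{2K_0}{\tau}\Big)^{-1/2}\dist_\tau(D,D').
\]
By Lemma~\ref{lem:flux}, the left-hand side tends uniformly to $W_2(\delta_D,\delta_{D'})$. By Birkhoff's theorem on doubly stochastic matrices, this equals $\dist_\infty(D,D')$.

For the upper bound we use the minimizing property in Lemma~\ref{lem:horizontal}, with two kinds of test fields. Let $D$ consist of distinct points.

First, let $z$ be a holomorphic coordinate centered at $z_j$, taken from a fixed finite atlas. Let $\chi$ be a cutoff function at the scale $\mu^{-1/2}$ around $z_j$. The pair $(\db\chi/z,\,-\chi\phi/z)$ solves $\db\psi+\alpha\phi=0$, and its class moves $z_j$ with velocity $\partial/\partial z$ and fixes the other points. Since $|\phi|\leqslant C\mu|z|$ by Lemma~\ref{lem:w}, its squared norm is at most $C\mu$. So the pullback of $\widehat g_\tau$ to $\Sigma^d$ is at most $C$ times the product metric, off the diagonals and hence everywhere. In particular, the functions $\dist_\tau$ are equicontinuous.

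Second, let $\zeta\in\Gamma(T)$ be holomorphic near $D$. The pair
\[
\big(w\zeta-(\db\zeta)\,\partial u,\ \zeta P\big)
\]
solves the same equation, and its class $X$ moves each $z_j$ with velocity $-\zeta(z_j)$. Off $D$, the function $-u$ is positive, subharmonic and bounded in $L^2$. So $(\db\zeta)\,\partial u$ is bounded in $L^2$, by Caccioppoli's inequality. Lemma~\ref{lem:w} gives $|P|^2+w^2=\mu w-\partial\db w$. With Lemma~\ref{lem:flux} we obtain
\[
g_{X\bar X}\leqslant2\pi\mu\Big(\sum_j|\zeta(z_j)|^2+o(1)\Big).
\]
Thus, off the diagonals, the upper limit of $\widehat g_\tau$ is at most the product metric.

The diagonals have real codimension two, so any two points of $\Sigma^d$ are joined by almost minimizing paths that avoid them except at the endpoints. Fatou's lemma gives $\limsup\dist_\tau\leqslant\dist_\infty$ pointwise. Together with the lower bound and equicontinuity, this proves Statement~(2).
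\end{proof}

\end{document}
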